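\documentclass{amsart}

\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Cb}{C_{\mathrm{b}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title[Weak error expansions for fractional noise]{Weak error expansions to all orders for differential equations driven by fractional Brownian motion}
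\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the weak error of standard one-step schemes for differential equations driven by a multidimensional fractional Brownian motion with Hurst index $H\in(\frac14,1)$ has a complete asymptotic expansion in powers of the step size and its logarithm. The exponents lie in an explicit set. For $H\le\frac12$ and schemes of order at least three, this set is generated by $4H-1$, $2H$ and $1$. Extrapolation therefore gives implementable methods of any prescribed weak order, and expectations can be computed with accuracy $\eps$ at cost $O(\eps^{-2-\tau})$ for every $\tau>0$. Neither ellipticity nor commutativity is assumed. The proof starts from an iterated trace formula for the weak error, which reduces the problem to deterministic estimates of covariance operators and lattice sums. For nondegenerate equations with $H\le\frac12$ we also expand the law of the Wong--Zakai approximation in total variation.
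\end{abstract}

\maketitle

\section{Introduction}

Let $B=(B^1,\dots,B^d)$ be a fractional Brownian motion with independent components and Hurst index $H\in(\frac14,1)$, and let $Y$ solve
\begin{equation}\label{eq:sde}
\dd Y(t)=V_0(Y(t))\,\dd t+\sum_{i=1}^dV_i(Y(t))\,\dd B^i(t),\ t\in(0,1];\quad Y(0)=y_0\in\R^m.
\end{equation}
The vector fields are of class $\Cb^\infty$, that is, bounded together with all their derivatives. We take the usual geometric solution, which is the limit in probability of the solutions driven by the piecewise linear interpolants of $B$, see \cite{CQ,FV}. Other time horizons are obtained by scaling.

Put $h=1/N$, $t_j=jh$ and $z_j=(h,B(t_{j+1})-B(t_j))\in\R^{1+d}$. We approximate $Y(1)$ by $Y^h=Y^h_N$, where
\begin{equation}\label{eq:scheme}
Y^h_{j+1}=\Psi(Y^h_j,z_j),\ j=0,\dots,N-1;\quad Y_0^h=y_0.
\end{equation}
The model case is the Wong--Zakai scheme, in which $\Psi(\cdot,z)$ is the time-one flow $\Psi_\infty(\cdot,z)$ of the vector field $\sum_{i=0}^dz^iV_i$. In general we assume that $\Psi$ is smooth and that, for some integer $r$ and all multi-indices $\alpha$,
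\begin{equation}\label{eq:order}
\begin{aligned}
&|\partial_{y,z}^\alpha(\Psi(y,z)-y)|\le C_\alpha\ee^{C_\alpha|z|},\\
&\Psi(y,z)=\Psi_\infty(y,z)+O(|z|^{r+1})\ \text{as }z\to0,\qquad (r+1)H>1.
\end{aligned}
\end{equation}
For $\Psi=\Psi_\infty$ we set $r=\infty$. Taylor and explicit Runge--Kutta methods of order $r>1/H-1$ satisfy \eqref{eq:order}. Examples are the Euler scheme for $H>\frac12$, the Milstein-type scheme of \cite{DNT} for $H>\frac13$, and the simplified third order scheme of \cite{FR} or the classical Runge--Kutta method for all $H>\frac14$. Our object is the weak error
\begin{equation}\label{eq:weak}
e(h)=\bE G(Y^h)-\bE G(Y(1)),\quad G\in\Cb^\infty(\R^m).
\end{equation}

For Brownian noise, Talay and Tubaro \cite{TT} expanded the weak error in powers of $h$, and this makes it possible to raise the order of a scheme by extrapolation. Their argument uses the Markov property. We solve the corresponding problem for \eqref{eq:sde}. Define
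\begin{equation}\label{eq:Gamma}
\begin{aligned}
\eta&=\min\Big(2H-\frac12,\ 2H-\frac2{r+1},\ 1-\frac1{r+1}\Big)>0,\\
\Gamma&=\{\gamma=2H\kappa+j:\ \kappa\in\N_0,\ j\in\Z,\ \gamma>0,\ \gamma\ge\kappa\eta\}.
\end{aligned}
\end{equation}
The set $\Gamma$ has finitely many points in every bounded interval. Our main result, Theorem \ref{thm:main}, says that for every $a>0$,
\begin{equation}\label{eq:expansion}
e(h)=\sum_{\gamma\in\Gamma,\ \gamma\le a}\ \sum_{0\le l\le3\gamma/\eta}c_{\gamma,l}(G)\,h^\gamma\log^lh+o(h^a)\quad\text{as }h\to0.
\end{equation}
If $r\ge3$ and $H\le\frac58$, then $\eta=2H-\frac12$, the last condition in \eqref{eq:Gamma} reads $j\ge-\kappa/2$, and $\Gamma$ is the additive semigroup generated by $4H-1$, $2H$ and $1$. Since the exponents do not depend on the equation, a fixed linear combination of runs of one scheme has any prescribed weak order (Corollary \ref{cor:extra}). Only increments of $B$ have to be simulated.

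The starting point is an idea of Kov\'acs, Larsson and Lindgren \cite{KLL}, who build on Debussche and Printems \cite{DP}. For linear stochastic evolution equations they write the exact and the discrete solution as terminal values of two drift-free Gaussian processes. Kolmogorov's equation then expresses the weak error as the trace of a Hessian against an operator of the form $(\tilde E-E)Q(\tilde E+E)^*$. No semigroup property of the approximation is needed, and the rate comes from a deterministic estimate in which all the available regularity is spent on the factor $\tilde E-E$. The solution of \eqref{eq:sde} is neither Gaussian nor Markovian, but it is a function of a Gaussian input. We therefore take the whole noise path as the state, let the drift-free processes run in an auxiliary time, and make the differential equation part of the test function.

Section \ref{sec:pre} contains background material and a moment bound for flows. In Section \ref{sec:rep} we iterate the trace formula and show that its $n$th remainder is bounded by the $n$th power of an \emph{operator} norm of the covariance error. Section \ref{sec:fbm} applies this to fractional noise. There we compare the discrete noise with a noise mollified at a scale $\delta$ slightly larger than $h$. The terms of the trace formula become lattice sums with weights that are smooth on the scale of the lattice, and these can be expanded to all orders. The coefficients depend on $\delta$, and we remove this dependence by comparing expansions on overlapping ranges of $h$. Bounded measurable test functions are treated in Section \ref{sec:tv}.

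Strong approximation of \eqref{eq:sde} is well understood. For $H\le\frac12$, schemes based on increments converge with any order below $2H-\frac12$, almost surely \cite{FR} and in every $L_q$ \cite{BFRS}. The limit law of the normalized error of the modified Euler scheme is found in \cite{LT} for $\frac13<H<\frac12$. Inahama \cite{InaWZ} obtains the same orders for the Wong--Zakai scheme in Malliavin--Sobolev norms and for approximations of the density.

Much less is known about the weak error. For $H>\frac12$, Hu, Liu and Nualart \cite{HLN} prove that the modified Euler scheme has weak order one and identify the leading term. For $H<\frac12$ the best published result that we know of is due to Le\'on, Liu and Tindel \cite{LLT}, who prove every order below $4H-1$ for that scheme when $H>\frac13$. With these strong and weak rates, multilevel Monte Carlo \cite{Giles,BFRS} has a cost bound of about $\eps^{-1-1/(4H-1)}$ for accuracy $\eps$, to be compared with $\eps^{-2-\tau}$ here. Small-time expansions of expectations are given in \cite{BC}, and cubature for $H>\frac12$ is studied in \cite{Pas}. Such local results cannot simply be concatenated, because the increments are dependent. The weak rates for rough volatility models in \cite{BJP,FSW,AK} concern It\^o integrals with fractional integrands, which is a different problem. We are not aware of an earlier complete expansion, or of an implementable scheme of arbitrarily high weak order, for the general equation \eqref{eq:sde} with any $H\ne\frac12$.

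\section{Preliminaries}\label{sec:pre}

Let $\cH=L_2(0,1)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. We extend its elements by zero to $\R$, and we let $\pi_h$ be the orthogonal projection onto the functions that are constant on each cell $[t_j,t_{j+1})$. We write $\N=\{1,2,\dots\}$ and
\[
|f|_\sigma^2=\int_\R|\hat f(\xi)|^2|\xi|^{2\sigma}\,\dd\xi,\qquad\hat f(\xi)=\int_\R\ee^{-\ii\xi t}f(t)\,\dd t.
\]
For $0<s<\frac12$ we have the standard identity
\begin{equation}\label{eq:slob}
|f|_s^2=c_s\iint_{\R^2}\frac{|f(u)-f(v)|^2}{|u-v|^{1+2s}}\,\dd u\,\dd v.
\end{equation}

\begin{lemma}\label{lem:sob}
Let $0<s<\frac12$. For nonoverlapping intervals $J_j$ we have
\begin{equation}\label{eq:step}
\Big|\sum_jc_j1_{J_j}\Big|_s^2\le C\sum_jc_j^2|J_j|^{1-2s}.
\end{equation}
For $f\in\cH$ and $-1\le\sigma\le s$ we have
\begin{equation}\label{eq:proj}
\|f\|+|\pi_hf|_s\le C|f|_s,\qquad|f-\pi_hf|_\sigma\le Ch^{s-\sigma}|f|_s.
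\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:slob}, the left side of \eqref{eq:step} is at most
\[
4c_s\sum_jc_j^2\int_{J_j}\int_{\R\setminus J_j}|u-v|^{-1-2s}\,\dd u\,\dd v,
\]
which gives \eqref{eq:step}. Restricting \eqref{eq:slob} to $(0,1)\times(1,2)$ gives $\|f\|\le C|f|_s$. If $I\ne J$ are cells of the grid $h\Z$, the average of $|u-v|^{-1-2s}$ over $I\times J$ is at most $C$ times its infimum, because $s<\frac12$. Jensen's inequality on each such square gives $|\pi_hf|_s\le C|f|_s$. Next,
\[
\|f-\pi_hf\|^2=\sum_I\frac1{2h}\iint_{I\times I}|f(u)-f(v)|^2\,\dd u\,\dd v\le Ch^{2s}|f|_s^2.
\]
The primitive of $f-\pi_hf$ vanishes on the grid, so $|f-\pi_hf|_{-1}\le Ch\|f-\pi_hf\|$. This proves the last bound for $\sigma=-1$. It also holds for $\sigma=s$, and H\"older's inequality gives the other cases.
\end{proof}

By a covariance operator we mean a selfadjoint, positive semidefinite, trace class operator $Q$ on $\cH$. We let $X_Q$ denote an $\cH^d$-valued random variable whose components are independent and $N(0,Q)$-distributed. For a bounded selfadjoint operator $\cO$ on $\cH$ we put
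\[
\|\cO\|_s=\sup\{|\langle\cO f,f\rangle|:\ f\in\cH,\ |f|_s\le1\}.
\]

For $x\in\cH^d$, with $x^0\equiv1$, let $\varphi_{u,v}$ be the flow of $\dot y=\sum_{i=0}^dV_i(y)x^i(t)$, and let $P_{u,v}f=P_{u,v}(x)f=f\circ\varphi_{u,v}$. We regard vector fields as first order differential operators. Then $P_{u,t}P_{t,v}=P_{u,v}$ and, for almost all times,
\begin{equation}\label{eq:Pder}
\partial_vP_{u,v}=\sum_{i=0}^dx^i(v)P_{u,v}V_i,\qquad\partial_uP_{u,v}=-\sum_{i=0}^dx^i(u)V_iP_{u,v}.
\end{equation}
We set
\[
\Lambda_l(x)=\sup_{0\le u\le v\le1}\|P_{u,v}(x)\|_{\Cb^l\to\Cb^l}.
\]
Gronwall's lemma gives $\Lambda_l(x)\le C\ee^{C\|x\|}$. For bounds that survive as the noise becomes rough we need three results from rough path theory.

Let $3<p<4$. For an absolutely continuous path $w$, let $w^{(n)}(J)$ be its $n$-fold iterated integral over the interval $J$, so that $w(J)=w^{(1)}(J)$ is the increment. Put
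\[
\|w\|_{p,I}^p=\sum_{n=1}^3\sup\sum_j|w^{(n)}(J_j)|^{p/n},\qquad[w]_{q,I}^q=\sup\sum_j|w(J_j)|^q,
\]
with suprema over the partitions $(J_j)$ of $I$. Both expressions are superadditive in $I$ and continuous in its endpoints. The following statements are taken from \cite[Theorem 15.33, Theorem 9.33 and Section 11.2]{FV}; for the form of the hypothesis in (i), see also \cite{FVnote}.

\begin{theorem}\label{thm:rough}
Let $3<p<4$, and let all paths be absolutely continuous on $[0,1]$.
\begin{enumerate}
\item[(i)] Let $w$ be a centered Gaussian process with independent components, and let $1\le\varrho<p/2$. Suppose that each component satisfies
\[
\sum_{j,k}|\bE\,w^i(I_j)w^i(J_k)|^\varrho\le C_0|I|
\]
for all partitions $(I_j)$, $(J_k)$ of any interval $I$. Then $\bE\|w\|_{p,[0,1]}^2$ is bounded in terms of $C_0$, $p$, $\varrho$ and the dimension.
\item[(ii)] If $q\ge1$ and $1/p+1/q>1$, then $\|w+g\|_{p,I}\le C(\|w\|_{p,I}+[g]_{q,I})$.
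\item[(iii)] If $\|w\|_{p,I}\le1$, then the spatial derivatives of orders $1,\dots,l$ of the flow over $I$ of $\dd y=\sum_iV_i(y)\,\dd w^i$ are bounded in terms of $p$, $l$ and the $\Cb^\infty$ vector fields $V_i$.
\end{enumerate}
\end{theorem}

The next lemma adapts the integrability argument of Cass, Litterer and Lyons \cite{CLL} to the norm $\|\cdot\|_s$. The exponent $q$ in the proof is the one found in \cite{FGGR}.

\begin{lemma}\label{lem:flow}
Let $0<s<\frac14$. Let $X=(X^1,\dots,X^d)$ have independent components $X^i\sim N(0,Q_i)$ with $\|Q_i\|_s\le C_0$. Then, for all $l$ and $n$, the moment $\bE\Lambda_l(X)^n$ is bounded in terms of $s,C_0,l,n$ and the vector fields.
\end{lemma}

\begin{proof}
Let $\beta=\frac12-s>\frac14$ and $w(t)=\int_0^tX(u)\,\dd u$. By \eqref{eq:step},
\begin{equation}\label{eq:schur}
\bE\Big|\sum_jc_jw^i(J_j)\Big|^2\le C\sum_jc_j^2|J_j|^{2\beta}.
\end{equation}
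Given two partitions of $I$, put $m_{jk}=|I_j||J_k|$ and $a_{jk}=m_{jk}^{-\beta}\bE\,w^i(I_j)w^i(J_k)$. By \eqref{eq:schur}, the matrix $(a_{jk})$ has bounded operator norm, so its rows and columns are bounded in $\ell_2$. Since $m_{jk}^{1/2}\le|I_j|+|J_k|$, we get $\sum a_{jk}^2m_{jk}^{1/2}\le C|I|$. Let $\varrho=4/(1+4\beta)<2$, so that $(\beta-\frac14)\varrho=1-\varrho/2$. H\"older's inequality gives
\[
\sum_{j,k}|a_{jk}m_{jk}^\beta|^\varrho\le\Big(\sum_{j,k}a_{jk}^2m_{jk}^{1/2}\Big)^{\varrho/2}\Big(\sum_{j,k}m_{jk}\Big)^{1-\varrho/2}\le C|I|^{2-\varrho/2}\le C|I|.
\]
Fix $p\in(\max(3,2\varrho),4)$. By Theorem \ref{thm:rough}(i) there is a constant $C_1$ such that $\bP(\|w\|_{p,[0,1]}\le C_1)\ge\frac12$.

Let $g$ be a Cameron--Martin path of $w$ of norm at most $R$. By duality, \eqref{eq:schur} implies $\sum_j|g(J_j)|^2|J_j|^{-2\beta}\le CR^2$ for every partition. Put $q=1/(\beta+\frac12)<\frac43$. Then $\beta q=1-q/2$, and H\"older's inequality gives $[g]_{q,[0,1]}\le CR$. Note that $1/p+1/q>1$.

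Let $\cN$ be the largest number of nonoverlapping intervals $I$ on which the path $(t,w(t))$ has $\|\cdot\|_{p,I}\ge1$. Any $[u,v]$ splits into at most $\cN+1$ intervals on which this quantity is at most one. Hence $\Lambda_l(X)\le C^{\cN+1}$ by Theorem \ref{thm:rough}(iii). By Borell's isoperimetric inequality, with probability at least $1-\ee^{-R^2/2}$ we can write $w=w'+g$, where $\|w'\|_{p,[0,1]}\le C_1$ and $g$ is as above. We apply Theorem \ref{thm:rough}(ii) to $(0,w')+(t,g)$. On each interval counted by $\cN$, either $\|w'\|_{p,I}$ or $[(t,g)]_{q,I}$ is at least a fixed positive constant. By superadditivity, $\cN\le C(1+R^q)$ on this event. As $q<2$, all exponential moments of $\cN$ are bounded.
\end{proof}

\section{An error representation formula}\label{sec:rep}

Let $\cC$ be the class of smooth functions $F\colon\cH^d\to\R$ whose Fr\'echet derivatives satisfy $\|F^{(n)}(x)\|\le C_n\ee^{C_n\|x\|}$ for all $n\ge0$. For a selfadjoint trace class operator $\cO$ on $\cH$, acting componentwise on $\cH^d$, define
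\[
\cA_\cO F(x)=\tfrac12\Tr\big(F''(x)\cO\big).
\]
The spectral decomposition of $\cO$ shows that $\cA_\cO$ maps $\cC$ into itself and that
\begin{equation}\label{eq:trbound}
|\cA_{\cO_1}\cdots\cA_{\cO_n}F(x)|\le d^n\|F^{(2n)}(x)\|\prod_{j=1}^n\|\cO_j\|_{\Tr}.
\end{equation}

For $n=1$ the following formula is that of \cite[Theorem 3.1]{KLL} with constant coefficients. In finite dimensions it is the classical Gaussian interpolation formula.

\begin{theorem}\label{thm:rep}
Let $Q,\tilde Q$ be covariance operators, $\cO=\tilde Q-Q$ and $F\in\cC$. Then, for all $n\ge1$,
\begin{equation}\label{eq:rep}
\bE F(X_{\tilde Q})=\sum_{l=0}^{n-1}\frac1{l!}\bE\cA_\cO^lF(X_Q)+\int_0^1\frac{(1-\theta)^{n-1}}{(n-1)!}\bE\cA_\cO^nF(X_{Q+\theta\cO})\,\dd\theta.
\end{equation}
\end{theorem}

\begin{proof}
Let $W$ and $\tilde W$ be independent $\cH^d$-valued Wiener processes with independent components and covariances $Q$ and $\tilde Q$. The function $U(x,\theta)=\bE F(x+W(1)-W(\theta))$ solves Kolmogorov's equation $\partial_\theta U+\cA_QU=0$. It\^o's formula \cite[Theorem 4.17]{DZ} gives
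\[
\frac{\dd}{\dd\theta}\bE U(\tilde W(\theta),\theta)=\bE(\partial_\theta U+\cA_{\tilde Q}U)(\tilde W(\theta),\theta)=\bE\cA_\cO U(\tilde W(\theta),\theta).
\]
All terms are integrable, and the stochastic integral has mean zero, by the growth bounds on $F$ and Fernique's theorem. The variable $\tilde W(\theta)+W(1)-W(\theta)$ has the law of $X_{Q+\theta\cO}$. Hence
\[
\frac{\dd}{\dd\theta}\bE F(X_{Q+\theta\cO})=\bE\cA_\cO F(X_{Q+\theta\cO}).
\]
Since $\cA_\cO F\in\cC$, this can be iterated, and \eqref{eq:rep} is Taylor's formula in $\theta$.
\end{proof}

We apply the formula to the following functions. Let $\bL=(L_1,\dots,L_\nu)$ be a tuple of differential operators on $\R^m$ with $\Cb^\infty$ coefficients, and let $\bu$ belong to the simplex $\Delta_\nu=\{0\le u_1\le\dots\le u_\nu\le1\}$. Put
\begin{equation}\label{eq:F}
F_{\bL,\bu}(x)=\big(P_{0,u_1}L_1P_{u_1,u_2}L_2\cdots L_\nu P_{u_\nu,1}G\big)(y_0).
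\end{equation}
For $\nu=0$ this is $G(\varphi_{0,1}(y_0))$. From \eqref{eq:Pder} we get
\[
P_{u,v}(x+g)-P_{u,v}(x)=\sum_{i=1}^d\int_u^vP_{u,t}(x+g)V_iP_{t,v}(x)\,g^i(t)\,\dd t.
\]
It follows that $F_{\bL,\bu}\in\cC$ and that $F_{\bL,\bu}^{(n)}(x)$ has a bounded integral kernel $D^{i_1}_{v_1}\cdots D^{i_n}_{v_n}F_{\bL,\bu}(x)$. This kernel is again of the form \eqref{eq:F}: the operators $V_{i_1},\dots,V_{i_n}$ are inserted at the times $v_1,\dots,v_n$, and all times are arranged in increasing order. In particular, if $\cO$ has the kernel $K$, then
\begin{equation}\label{eq:kernel}
\cA_\cO F_{\bL,\bu}=\frac12\sum_{i=1}^d\int_0^1\!\!\int_0^1D^i_vD^i_{v'}F_{\bL,\bu}\,K(v,v')\,\dd v\,\dd v'.
\end{equation}

The trace norms in \eqref{eq:trbound} blow up for approximations of fractional noise. For the functions \eqref{eq:F} they can be replaced by $\|\cdot\|_s$. In the proof we differentiate along independent Gaussian paths, as Inahama does in \cite{Ina14}.

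\begin{theorem}\label{thm:smooth}
Let $0<s<\frac14$, let $Q,\tilde Q$ be covariance operators with $\|Q\|_s,\|\tilde Q\|_s\le C_0$, and put $\cO=\tilde Q-Q$. Then, for all $\bL$ and $n\ge1$,
\[
\sup_{\bu\in\Delta_\nu}\Big|\bE F_{\bL,\bu}(X_{\tilde Q})-\sum_{l=0}^{n-1}\frac1{l!}\bE\cA_\cO^lF_{\bL,\bu}(X_Q)\Big|\le C\|\cO\|_s^n,
\]
where $C$ depends on $Q$ and $\tilde Q$ only through $C_0$.
\end{theorem}

\begin{proof}
Write $F=F_{\bL,\bu}$. Since $\|Q+\theta\cO\|_s\le C_0$, by Theorem \ref{thm:rep} and homogeneity it suffices to prove
\begin{equation}\label{eq:goal}
|\bE\cA_\cO^nF(X_Q)|\le C
\end{equation}
for every covariance operator $Q$ with $\|Q\|_s\le C_0$ and every selfadjoint trace class $\cO$ with $\|\cO\|_s\le1$.

First let $Q_1,\dots,Q_n$ be covariance operators with $\|Q_j\|_s\le C_1$, and take $X_Q,X_{Q_1},\dots,X_{Q_n}$ independent. Then
\begin{equation}\label{eq:copies}
\bE\cA_{Q_1}\cdots\cA_{Q_n}F(X_Q)=2^{-n}\bE\,\partial_{\lambda_1}^2\cdots\partial_{\lambda_n}^2F\Big(X_Q+\sum_j\lambda_jX_{Q_j}\Big)\Big|_{\lambda=0}.
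\end{equation}
Choose $\zeta\in\Cb^\infty(\R)$ equal to the identity near zero. Consider the system for $(y,\lambda)\in\R^{m+n}$ given by
\[
\dot y=V_0(y)+\sum_{i=1}^dV_i(y)X_Q^i+\sum_{j=1}^n\sum_{i=1}^d\zeta(\lambda_j)V_i(y)X_{Q_j}^i,\qquad\dot\lambda=0.
\]
It has $\Cb^\infty$ vector fields and $(n+1)d$ independent driving components, so Lemma \ref{lem:flow} applies to it. For small $\lambda$, the function differentiated in \eqref{eq:copies} is the expression \eqref{eq:F} for this system, evaluated at $(y_0,\lambda)$. Its derivatives of order $2n$ are bounded by $C\Lambda_l^{\nu+1}$, where $\Lambda_l$ now denotes the largest of the flow norms of this system up to a sufficiently high order $l$. Hence \eqref{eq:copies} is bounded uniformly in $\bu$.

Now let $R_h$ be the selfadjoint finite rank operator with $\langle R_hf,f\rangle=|\pi_hf|_s^2$. Then $\|R_h\|_s\le C$ by \eqref{eq:proj}, and $\pm\pi_h\cO\pi_h\le R_h$. Therefore
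\[
\pi_h\cO\pi_h=Q_+-Q_-,\qquad Q_\pm=\tfrac12(R_h\pm\pi_h\cO\pi_h),\qquad0\le Q_\pm\le R_h.
\]
Expanding $(\cA_{Q_+}-\cA_{Q_-})^n$ and using the first step proves \eqref{eq:goal} for $\pi_h\cO\pi_h$, uniformly in $h$. As $h\to0$, this operator tends to $\cO$ in trace norm, and \eqref{eq:trbound} lets us pass to the limit.
\end{proof}

\section{Application to fractional Brownian motion}\label{sec:fbm}

\subsection{Estimates of the covariance}

The covariance of the Wiener integrals of a component of $B$ is
\[
\mathcal B(f,g)=c_H\int_\R\hat f(\xi)\overline{\hat g(\xi)}|\xi|^{1-2H}\,\dd\xi.
\]
The derivative of the piecewise linear interpolant of $B$ is a version of $X_{Q_h}$, where $\langle Q_hf,g\rangle=\mathcal B(\pi_hf,\pi_hg)$. The operator $Q_h$ has the kernel
\[
K_h(u,v)=h^{2H-2}\rho\big(\lfloor u/h\rfloor-\lfloor v/h\rfloor\big),\quad\rho(j)=\tfrac12\big(|j+1|^{2H}+|j-1|^{2H}-2|j|^{2H}\big).
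\]
Here $|\rho|\le\rho(0)=1$. Moreover, there is $\tilde\rho\in\Cb^\infty([0,\infty))$ such that
\begin{equation}\label{eq:rho}
\rho(j)=j^{2H-2}\tilde\rho(1/j),\quad j\in\N.
\end{equation}
Indeed, take $\tilde\rho(v)=((1+v)^{2H}+(1-v)^{2H}-2)/(2v^2)$ on $[0,\frac12]$ and extend it smoothly with $\tilde\rho(1)=\rho(1)$.

Let $S_\delta$ be the Fourier multiplier $\ee^{-\delta^2\xi^2}$ and define $\langle\bar Q_\delta f,g\rangle=\mathcal B(S_\delta f,S_\delta g)$. This covariance operator has the kernel
\begin{equation}\label{eq:barK}
\bar K_\delta(u,v)=\delta^{2H-2}\bar K((u-v)/\delta),\quad\bar K\in\Cb^\infty(\R).
\end{equation}

\begin{lemma}\label{lem:cov}
For every $\tau\in(0,1)$ there is $s\in(0,\frac14)$ such that, for $h\le\delta\le1$,
\[
\|Q_h\|_s+\|\bar Q_\delta\|_s\le C,\qquad\|Q_h-\bar Q_\delta\|_s\le C\delta^{(1-\tau)\eta}.
\]
\end{lemma}

\begin{proof}
Take $\max(0,\frac12-H)<s<\min(\frac14,2-2H)$ and put $\sigma=1-2H-s\in[-1,s]$. Splitting the integral at $|\xi|=1$ gives $\mathcal B(g,g)\le C(|g|_s^2+\|g\|_{L_1(\R)}^2)$. Both $\pi_h$ and $S_\delta$ are contractions in $L_1$ and uniformly bounded in $|\cdot|_s$, so the first claim follows from \eqref{eq:proj}.

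For the second claim we factor the covariance error as in \cite{KLL} and put the weaker norm on the difference:
\begin{align*}
|\langle(Q_h-\bar Q_\delta)f,f\rangle|&=\big|\mathcal B\big((\pi_h-S_\delta)f,(\pi_h+S_\delta)f\big)\big|\\
&\le c_H|(\pi_h-S_\delta)f|_\sigma\,|(\pi_h+S_\delta)f|_s\le C\delta^{s-\sigma}|f|_s^2.
\end{align*}
Here we used \eqref{eq:proj} and $1-\ee^{-\delta^2\xi^2}\le|\delta\xi|^{s-\sigma}$. When $s$ approaches its upper bound, $s-\sigma=2s+2H-1$ approaches $\min(2H-\frac12,3-2H)\ge\eta$.
\end{proof}

\begin{lemma}\label{lem:kernels}
The function $\bar\Phi^\delta_\bL(\bu)=\bE F_{\bL,\bu}(X_{\bar Q_\delta})$ is smooth on $\Delta_\nu$, and $|\partial^\alpha\bar\Phi^\delta_\bL|\le C_\alpha\delta^{-|\alpha|}$ for $\delta\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:barK}, $X=X_{\bar Q_\delta}$ has smooth paths, and $\partial_t^lX(t)=O(\delta^{-1-l})$ in every $L_q(\Omega)$, uniformly in $t$. By \eqref{eq:Pder},
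\[
\partial_{u_j}F_{\bL,\bu}(X)=\sum_{i=0}^dX^i(u_j)F_{\bL^{ij},\bu}(X),
\]
where $\bL^{ij}$ is $\bL$ with $L_j$ replaced by $V_iL_j-L_jV_i$. We iterate this identity and take expectations, using H\"older's inequality and Lemmas \ref{lem:flow} and \ref{lem:cov}.
\end{proof}

\subsection{Expansion of lattice sums}

This subsection is deterministic. Put $\Sigma_\kappa=\{0,2H,\dots,2H\kappa\}+\Z$. By a \emph{$(\kappa,\nu)$-space} we mean the span of the functions $h\mapsto h^\gamma\log^lh$, where $0\le l\le\nu$ and $\gamma$ runs through a finite subset of $\Sigma_\kappa$. Such a space is finite-dimensional and invariant under dilations of $h$.

We begin with a one-dimensional sum, in the spirit of Navot's extension of the Euler--Maclaurin formula \cite{Navot}. Let $\cY$ be a compact cube, possibly a point, and let $\Sigma\subset\R$ be a finite union of cosets of $\Z$. A sequence $f(x,\cdot)\in C^\infty(\cY)$, $x\in\N$, has \emph{type} $(\Sigma,l)$ if, for every $A$, it is a finite sum of terms
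\[
c(y)x^b\log^ix,\qquad c\in C^\infty(\cY),\ b\in\Sigma,\ 0\le i\le l,
\]
plus a remainder that is $O(x^{-A})$ in every $C^n(\cY)$. A family has this type \emph{uniformly} if, for each $A$, the pairs $(b,i)$ and the $C^n$ bounds on the coefficients and the remainder can be chosen the same for all its members.

\begin{lemma}\label{lem:EM}
Let $f(x,v,y)$ have type $(\Sigma,l)$, with parameters $(v,y)\in[0,1]\times\cY$. Then
\[
g(M,y)=\sum_{1\le x<M}f(x,x/M,y),\quad M\in\N,
\]
has type $(\Sigma\cup\Z,l+1)$. If $f$ vanishes for $v\ge\frac12$, then the expansion of $g$ holds for all real $M\ge1$. Both statements preserve uniformity.
\end{lemma}

\begin{proof}
The operations below are linear and involve finitely many derivatives in $v$. They commute with differentiation in $y$ and preserve uniform bounds, so we suppress $y$. Fix an integer $A$.

Suppose that $R(x,v)$ and its $v$-derivatives are $O(x^{-A-2})$, and let $\mu$ be Lebesgue measure or counting measure on $\N$. Taylor's formula in $v$ gives
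\begin{equation}\label{eq:fast}
\int_{[1,M)}R(x,x/M)\,\mu(\dd x)=\sum_{j<A}\frac{M^{-j}}{j!}\int_{[1,\infty)}x^j\partial_v^jR(x,0)\,\mu(\dd x)+O(M^{-A}).
\end{equation}
Indeed, the Taylor remainder is $O(M^{-A}x^{-2})$, and extending the integrals to infinity costs $O(M^{-A-1})$. This takes care of the remainder in a sufficiently long expansion of $f$.

It remains to sum $\phi(x)=c(x/M)x^b\log^ix$. Since $1/M=(x/M)x^{-1}$, the derivative $\phi^{(j)}$ is a sum of functions of the same form, with $b-j$ in place of $b$ and no higher power of the logarithm. The Euler--Maclaurin formula reads
\[
\sum_{1\le x<M}\phi(x)=\int_1^M\phi\,\dd x+\sum_{j<n}\beta_j\big(\phi^{(j)}(M)-\phi^{(j)}(1)\big)+\int_1^M\tilde\beta_n\,\phi^{(n)}\,\dd x,
\]
with constants $\beta_j$ and a bounded periodic function $\tilde\beta_n$. If $f$ vanishes for $v\ge\frac12$, we multiply its expansion by a cutoff in $v$, so that $c$ vanishes near $1$. The formula then holds for real $M$ as well.

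For large $n$ the last integral is covered by \eqref{eq:fast}. The value $\phi^{(j)}(M)$ is $M^{b-j}$ times a polynomial in $\log M$ of degree at most $i$, and $\phi^{(j)}(1)$ is a smooth function of $1/M$. In the first integral we write $c(v)=\sum_{j<n}c_jv^j+v^n\tilde c(v)$, with $n\ge A$ and $n+b>0$. The polynomial part integrates to a combination of $M^{-j}$ and $M^{b+1}\log^{i'}M$ with $i'\le i+1$. The rest contributes
\[
M^{b+1}\int_0^1v^{b+n}\log^i(Mv)\,\tilde c(v)\,\dd v+O(M^{-n}).
\]
All these terms have the required form.
\end{proof}

Multiple sums are reduced to Lemma \ref{lem:EM} by ordering the variables, which is Hepp's sector decomposition \cite{Hepp}. For $g\in\N^k$ and $I\subset\{1,\dots,k\}$ we write $g_I=\sum_{i\in I}g_i$.

\begin{lemma}\label{lem:near}
Let $I_1,\dots,I_\kappa$ be nonempty subsets of $\{1,\dots,k\}$. Let $\phi(\eps,\xi)$ range over a bounded subset of $\Cb^\infty([0,1]\times[0,\infty)^k)$ and vanish when $\max_i\xi_i\ge\frac12$. For every $A$ there are a $(\kappa,k)$-space $\cP$ and a constant $C$ such that, for each $\phi$, some $p\in\cP$ satisfies
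\[
\Big|\eps^{2H\kappa}\sum_{g\in\N^k}\phi(\eps,\eps g)\prod_{j=1}^\kappa\rho(g_{I_j})-p(\eps)\Big|\le C\eps^A,\quad0<\eps\le1.
\]
\end{lemma}

\begin{proof}
For $k=0$ this is Taylor's formula. Otherwise we split $\N^k$ according to the equalities and strict inequalities between the coordinates. Each part is parametrized by the distinct values $x_1<\dots<x_n$ of the coordinates, where $n\le k$. Only $x_n<M:=1/\eps$ contributes. Introduce the ratios
\[
v_0=1/x_1,\quad v_i=x_i/x_{i+1}\ \ (1\le i<n),\quad v_n=x_n/M.
\]
Then $\eps$ and all $\eps g_i$ are products of ratios. If $x_i$ is the largest coordinate with index in $I$, then $g_I=x_i\theta_I$, where $\theta_I$ is a polynomial in the ratios with $\theta_I\ge1$ on the unit cube. Also $1/g_I=v_0\cdots v_{i-1}/\theta_I$. By \eqref{eq:rho}, the summand is therefore
\[
x_1^{(2H-2)\kappa_1}\cdots x_n^{(2H-2)\kappa_n}f(v_0,\dots,v_n),\qquad\kappa_1+\dots+\kappa_n=\kappa,
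\]
where $f$ lies in a bounded subset of $C^\infty([0,1]^{n+1})$ and vanishes for $v_n\ge\frac12$.

By Taylor's formula in $v_0$, the sequence $x_1^{(2H-2)\kappa_1}f(1/x_1,\cdot)$ has type $(\Sigma_{\kappa_1},0)$. We sum over $x_1<x_2$ by Lemma \ref{lem:EM} and multiply by $x_2^{(2H-2)\kappa_2}$. The result is a sequence in $x_2$ of type $(\Sigma_{\kappa_1+\kappa_2},1)$ with parameters $v_2,\dots,v_n$. We continue in this way and use the statement for real $M$ in the last sum. This gives an expansion in $M^b\log^lM$ with $b\in\Sigma_\kappa$ and $l\le n$. Finally, $2H\kappa-\Sigma_\kappa=\Sigma_\kappa$.
\end{proof}

A \emph{graph integral} with $\nu$ vertices and $\kappa$ edges is a family of functionals
\[
J_h(\psi)=\int_{0\le u_1<\dots<u_\nu<1}\psi(\bu)\prod_{n=1}^\kappa K_h(u_{i_n},u_{j_n})\,\mu_1(\dd u_1)\cdots\mu_\nu(\dd u_\nu).
\]
The pairs $(i_n,j_n)$ are fixed, and repetitions and loops are allowed. Each $\mu_i$ is either Lebesgue measure for all $h$, or $h$ times the counting measure on the grid for all $h$. We write $|J_h|$ for the total variation of the measure that defines $J_h$. For $\nu=0$ we set $J_h(\psi)=\psi$.

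\begin{theorem}\label{thm:graph}
Let $J_h$ be a graph integral with $\nu$ vertices and $\kappa$ edges, and fix constants $C_\alpha$. There is $c=c(\nu,\kappa)$ and, for every $A$, there are a $(\kappa,\nu)$-space $\cP$ and a constant $C$ with the following property. If $\delta\le1/(\nu+1)$ and $\psi\in C^\infty(\Delta_\nu)$ satisfies $|\partial^\alpha\psi|\le C_\alpha\delta^{-|\alpha|}$ for all $\alpha$, then there is $p\in\cP$ such that
\[
|J_h(\psi)-p(h)|\le Ch^{-c}(h/\delta)^A\quad\text{for all }h=1/N\le\delta.
\]
\end{theorem}

\begin{proof}
We may assume $\nu\ge1$. By Stein's extension theorem \cite[Chapter VI]{Stein}, we extend $\psi$ to $\R^\nu$ with bounds of the same form. Put $\eps=h/\delta\in[h,1]$.

Let $0\le n_1<\dots<n_k<N$ be the indices of the cells that contain the points $u_i$. Then $u_i=h(n_{\iota(i)}+\vartheta_i)$, where $\iota$ is a nondecreasing surjection onto $\{1,\dots,k\}$ and $\vartheta\in[0,1)^\nu$. We treat each $\iota$ separately. The variable $\vartheta$ is integrated against $h^\nu$ times a finite measure $\mu$ that does not depend on $h$. Define
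\[
\Theta(\eps,y)=\int\psi\big(\delta(y_{\iota(1)}+\eps\vartheta_1),\dots,\delta(y_{\iota(\nu)}+\eps\vartheta_\nu)\big)\,\mu(\dd\vartheta).
\]
These functions form a bounded set in $\Cb^\infty([0,1]\times\R^k)$. We use as variables the gaps
\[
g_0=n_1+1,\quad g_i=n_{i+1}-n_i\ \ (1\le i<k),\quad g_k=N-n_k,
\]
which are positive integers with sum $N+1$. An edge within one cell contributes $\rho(0)=1$, and any other edge contributes $\rho(g_I)$ for a nonempty set $I$ of gaps. Thus we must expand
\begin{equation}\label{eq:gapsum}
h^{\nu+(2H-2)\kappa}\sum_g\Theta(\eps,\eps n)\prod_I\rho(g_I).
\end{equation}

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$, and put $\xi_i=\eps g_i$. We insert $1=\prod_{i=0}^k(\chi(\xi_i)+(1-\chi(\xi_i)))$, expand, and consider one of the resulting terms. Call a gap short if it carries the factor $\chi$, and long otherwise. We have
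\[
\xi_0+\dots+\xi_k=1/\delta+\eps>k+1,
\]
so the term vanishes unless some gap is long. We use this relation to eliminate one long gap. Let $g'$ denote the short gaps, and $g''$ the $k''$ remaining long ones. The cutoffs force all long gaps to be positive. Hence the coordinates of $g'$ run freely through $\N$, and those of $g''$ through $\Z$. The eliminated variable $\xi_i$ and the vector $\eps n$ are affine functions of $(\eps,\xi',\xi'')$. Their linear parts are fixed, and their constant terms depend only on $\delta$.

Let $\kappa'$ of the sets $I$ consist of short gaps, and let $\kappa''$ contain a long gap. For the latter, $\xi_I\ge\frac14$ on the support of the cutoffs, and
\[
\rho(g_I)=\eps^{2-2H}\xi_I^{2H-2}\tilde\rho(\eps/\xi_I)
\]
by \eqref{eq:rho}. Consequently the summand has the form
\[
\eps^{(2-2H)\kappa''}\,\Xi(\eps,\eps g',\eps g'')\prod_{I\text{ short}}\rho(g_I).
\]
The function $\Xi(\eps,\xi',\xi'')$ depends on $\psi$ and $\delta$, but not on $h$. It is smooth for $\eps\in[0,1]$, $\xi'\ge0$ and $\xi''\in\R^{k''}$, with uniformly bounded derivatives of every order. It vanishes unless all $\xi_i'<\frac12$ and $0\le\xi_i''\le2/\delta$. Poisson's summation formula gives
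\[
\sum_{g''\in\Z^{k''}}\Xi(\eps,\xi',\eps g'')=h^{-k''}\big(\phi(\eps,\xi')+O(\eps^A)\big),\qquad\phi=\delta^{k''}\int\Xi\,\dd\xi''.
\]
At most $h^{-\nu}$ values of $g'$ contribute, so the error here is admissible. The functions $\phi$ satisfy the assumptions of Lemma \ref{lem:near}. Our part of \eqref{eq:gapsum} therefore equals
\[
h^{\nu+(2H-2)\kappa-k''}\eps^{(2-2H)\kappa''-2H\kappa'}\tilde p(\eps)+O(h^{-c}\eps^A),
\]
with $\tilde p$ in a fixed $(\kappa',\nu)$-space and $c$ independent of $A$. Since $\eps=h/\delta$ and $\kappa'+\kappa''\le\kappa$, the first term, as a function of $h$, lies in a fixed $(\kappa,\nu)$-space.
\end{proof}

The function $p$ in Theorem \ref{thm:graph} depends on $\delta$. This dependence will be removed by the next lemma, an iteration of the kind familiar from Campanato's characterization of H\"older spaces.

\begin{lemma}\label{lem:glue}
Let $\cP$ be a $(\kappa,\nu)$-space and let $f$ be a function of $h=1/N$. Suppose that for every large integer $i$ there is $p_i\in\cP$ with
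\[
|f(h)-p_i(h)|\le C2^{-ia},\quad2^i\le N\le2^{i+2}.
\]
Then there is $p\in\cP$ such that $f(h)=p(h)+O(h^{a'})$ for every $a'<a$.
\end{lemma}

\begin{proof}
The function $x\mapsto(p_{i+1}-p_i)(2^{-i}x)$ belongs to $\cP$ and is $O(2^{-ia})$ at the points $x=2^i/N$ with $2^{i+1}\le N\le2^{i+2}$. These points become dense in $[\frac14,\frac12]$, and $\cP$ is finite-dimensional. Hence, for large $i$, all coefficients of this function are $O(2^{-ia})$. Undoing the dilation, we see that the coefficient of $h^\gamma\log^lh$ in $p_{i+1}-p_i$ is $O(i^\nu2^{i(\gamma-a)})$.

For $\gamma<a$ the corresponding coefficient of $p_i$ thus converges, with error $O(i^\nu2^{i(\gamma-a)})$. For $\gamma\ge a$ it is $O(i^{\nu+1}2^{i(\gamma-a)})$. Let $p$ consist of the limiting terms with $\gamma<a$. Then $|p_i(h)-p(h)|\le Ci^{2\nu+1}2^{-ia}$ for $2^i\le N\le2^{i+2}$.
\end{proof}

\subsection{Weak error expansion for one-step schemes}

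We first express the scheme in terms of graph integrals of the functions
\[
\Phi^h_\bL(\bu)=\bE F_{\bL,\bu}(X_{Q_h}).
\]
These are bounded uniformly in $h$ and $\bu$, by Lemmas \ref{lem:flow} and \ref{lem:cov}.

\begin{lemma}\label{lem:dyson}
Assume \eqref{eq:order}. Then $e(h)\to0$. Moreover, for every $a>0$ there is a finite list, independent of $h$, of integers $b$, graph integrals $J_h$ and tuples $\bL$ such that
\begin{equation}\label{eq:list}
\bE G(Y^h)=\sum h^bJ_h(\Phi_\bL^h)+O(h^a).
\end{equation}
Each term, with $\nu$ vertices and $\kappa$ edges, satisfies
\begin{equation}\label{eq:count}
h^b|J_h|\le Ch^{\kappa\eta},\qquad\kappa<a/\eta,\qquad\nu<\kappa+a/\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_{u,v}$ be associated with the derivative of the piecewise linear interpolant of $B$. For the Wong--Zakai scheme, $G(Y^h)=P_{0,1}G(y_0)$, and there is a single term with $\nu=\kappa=0$. In this case $e(h)\to0$ by the definition of $Y$.

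Let $r<\infty$ and define
\[
\tilde P_jf(y)=f(\Psi(y,z_j)),\qquad E_jf(y)=f\big(\Psi_\infty(\Psi(y,z_j),-z_j)\big)-f(y).
\]
Then $\tilde P_j=(I+E_j)P_{t_j,t_{j+1}}$. By \eqref{eq:order} and Taylor's formula in $z$, there are differential operators $L_\alpha$ with $\Cb^\infty$ coefficients such that, for all $n\ge r+1$ and all $l$,
\begin{equation}\label{eq:local}
\Big\|E_jf-\sum_{r<|\alpha|<n}z_j^\alpha L_\alpha f\Big\|_{\Cb^l}\le C|z_j|^n\ee^{C|z_j|}\|f\|_{\Cb^{l+n}}.
\end{equation}

Let $k_0$ be the least integer with $k_0\eta\ge a$. We expand $G(Y^h)=\tilde P_0\cdots\tilde P_{N-1}G(y_0)$ in the operators $E_j$. The terms with $k<k_0$ such factors are
\begin{equation}\label{eq:dyson}
\sum_{j_1<\dots<j_k}P_{0,t_{j_1}}E_{j_1}P_{t_{j_1},t_{j_2}}\cdots E_{j_k}P_{t_{j_k},1}G(y_0).
\end{equation}
We group the other terms by their last $k_0$ factors $E_j$. They add up to \eqref{eq:dyson} with $k=k_0$ and with $\tilde P_0\cdots\tilde P_{j_1-1}$ in place of $P_{0,t_{j_1}}$. This first operator is a contraction in the supremum norm, and none of its derivatives is needed. We have $z_j=O(h^H)$ in every $L_q(\Omega)$. Hence Lemma \ref{lem:flow} and \eqref{eq:local} with $n=r+1$ show that this last sum is $O(h^{k_0((r+1)H-1)})$ in $L_1(\Omega)$. That is $O(h^a)$, because
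\[
(r+1)H-1=\tfrac{r+1}2\big(2H-\tfrac2{r+1}\big)\ge\eta.
\]
The case $k_0=1$ compares the scheme with the Wong--Zakai scheme and gives $e(h)\to0$.

In \eqref{eq:dyson} we now use \eqref{eq:local} with $nH\ge a+k_0$. Up to $O(h^a)$, the expectation becomes a finite sum of terms
\[
\sum_{j_1<\dots<j_k}\bE\big(z_{j_1}^{\alpha_1}\cdots z_{j_k}^{\alpha_k}F_{\bL,(t_{j_1},\dots,t_{j_k})}(X_{Q_h})\big),\qquad|\alpha_i|\ge r+1,
\]
with $\bL=(L_{\alpha_1},\dots,L_{\alpha_k})$. Let the monomial contain $\kappa_0$ factors $z^0_j=h$. We remove its Gaussian factors by Gaussian integration by parts. Each factor $z_j^i$ is either paired with another factor $z^i_{j'}$, giving $h^2K_h(t_j,t_{j'})$, or is replaced by the operator $h\int_0^1K_h(t_j,v)D^i_v\,\dd v$ acting on $F$. Consider a term with $\kappa_1$ pairs and $\kappa_2$ derivatives. After splitting the domain according to the order of the times, it is a sum of terms as in \eqref{eq:list}, with $\kappa=\kappa_1+\kappa_2$ and $\nu=k+\kappa_2<a/\eta+\kappa$.

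By \eqref{eq:rho}, and since $\rho(j)=0$ for $j\ne0$ when $H=\frac12$,
\[
h^2|K_h|\le h^{2H},\qquad h\int_0^1|K_h(t_j,v)|\,\dd v\le Ch^{\min(2H,1)}.
\]
We also have $\kappa_0+2\kappa_1+\kappa_2\ge(r+1)k$. Thus $h^b|J_h|\le Ch^\omega$, where
\begin{align*}
\omega&=\kappa_0+2H\kappa_1+\min(2H,1)\kappa_2-k\\
&\ge\kappa_1\Big(2H-\frac2{r+1}\Big)+\kappa_2\Big(\min(2H,1)-\frac1{r+1}\Big)\ge\kappa\eta.
\end{align*}
The terms with $\kappa\eta\ge a$ are $O(h^a)$, and we drop them from the list.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $H\in(\frac14,1)$, let $V_0,\dots,V_d$ be of class $\Cb^\infty$, and let the scheme \eqref{eq:scheme} satisfy \eqref{eq:order}. Define $\eta$ and $\Gamma$ by \eqref{eq:Gamma}. There are continuous linear functionals $c_{\gamma,l}$ on $\Cb^\infty(\R^m)$ with the following property. For every $a>0$ there are $a'>a$, $R$ and $C$ such that
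\begin{equation}\label{eq:main}
\Big|e(h)-\sum_{\gamma\in\Gamma,\ \gamma\le a}\ \sum_{0\le l\le3\gamma/\eta}c_{\gamma,l}(G)\,h^\gamma\log^lh\Big|\le C\|G\|_{\Cb^R}\,h^{a'}
\end{equation}
for all $G\in\Cb^\infty(\R^m)$ and all $h=1/N$.
\end{theorem}

\begin{proof}
Fix $G$, $a>0$ and $\tau\in(0,1)$, and take $s$ from Lemma \ref{lem:cov}. For a large integer $i$, put $\delta=2^{-i(1-\tau)}$ and let $2^i\le N\le2^{i+2}$. Then $h/\delta\le2^{-i\tau}$.

Consider a term of \eqref{eq:list}, and let $n\ge1$ be the least integer with $(\kappa+n)\eta\ge a$. We apply Theorem \ref{thm:smooth} with $\tilde Q=Q_h$ and $Q=\bar Q_\delta$. By Lemma \ref{lem:cov},
\[
\Phi^h_\bL(\bu)=\sum_{l=0}^{n-1}\frac1{l!}\bE\cA^l_{Q_h-\bar Q_\delta}F_{\bL,\bu}(X_{\bar Q_\delta})+O(\delta^{n(1-\tau)\eta}),
\]
uniformly in $\bu$. By \eqref{eq:count}, the remainder contributes at most
\[
Ch^{\kappa\eta}\delta^{n(1-\tau)\eta}\le C2^{-i(1-\tau)^2a}
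\]
to $h^bJ_h(\Phi^h_\bL)$.

In the $l$th term we use \eqref{eq:kernel} $l$ times, with $K=K_h-\bar K_\delta$. We expand the product of these kernels and split the domain according to the order of the times. The result is a finite linear combination of expressions $h^bJ'_h(\psi)$. The graph integral $J_h'$ has at most $\kappa+l<a/\eta$ edges, and it has $\nu+2l<3a/\eta$ vertices. The weight $\psi$ is the product of a function $\bar\Phi^\delta_{\bL'}$ and at most $l$ factors $\bar K_\delta$, so it does not depend on $h$. By Lemma \ref{lem:kernels} and \eqref{eq:barK}, Theorem \ref{thm:graph} applies to $\delta^{2l}\psi$, with constants independent of $i$. It approximates $h^bJ_h'(\psi)$ with an error at most $Ch^{b-c-2l}2^{-i\tau A}$. Since $c$ does not depend on $A$, we can choose $A$ so that this is $O(2^{-ia})$.

Adding the terms, we obtain a $(\kappa_*,\nu_*)$-space $\cP$, independent of $i$, with $\kappa_*<a/\eta$ and $\nu_*<3a/\eta$, and functions $p_i\in\cP$ such that
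\[
|e(h)-p_i(h)|\le C2^{-i(1-\tau)^2a},\quad2^i\le N\le2^{i+2}.
\]
Lemma \ref{lem:glue} gives $p\in\cP$ with $e(h)=p(h)+O(h^{(1-\tau)^3a})$.

The functions $h^\gamma\log^lh$ form an asymptotic scale. Hence the coefficient of $h^\gamma\log^lh$ in $p$ is the same for all $a$ and $\tau$ with $(1-\tau)^3a>\gamma$. We call it $c_{\gamma,l}(G)$. It vanishes for $\gamma\le0$, since $e(h)\to0$. Suppose that it is nonzero. For every $a>\gamma$ we may take $\tau$ small, and so $l<3a/\eta$ and $\gamma\in2H\kappa+\Z$ for some integer $\kappa$ with $0\le\kappa<a/\eta$. Letting $a\downarrow\gamma$ shows that $\gamma\in\Gamma$ and $l\le3\gamma/\eta$. This proves \eqref{eq:expansion} for every $a$.

Finally, $\Cb^\infty(\R^m)$ is a Fr\'echet space. By induction along the asymptotic scale, each $c_{\gamma,l}$ is a pointwise limit of continuous linear functionals, and is therefore continuous by the Banach--Steinhaus theorem. Choose $a'>a$ with $\Gamma\cap(a,a']=\emptyset$. The remainders in \eqref{eq:main}, divided by $h^{a'}$, are continuous functionals that are bounded for each $G$. The same theorem gives \eqref{eq:main}.
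\end{proof}

\begin{remark}
The set $\Gamma$ and the bound $3\gamma/\eta$ describe the terms that may occur. We do not claim that all of them do; for $H=\frac12$, for example, the classical expansion has no logarithms. The modified Euler scheme of \cite{HLN,LLT} does not satisfy \eqref{eq:order} and is not covered.
\end{remark}

\subsection{Schemes of arbitrary weak order}

Given $a>0$, define weights $\omega_0,\dots,\omega_n$ by
\begin{equation}\label{eq:weights}
\sum_{j=0}^n\omega_j\lambda^j=\prod_{\gamma\in\Gamma,\ \gamma\le a}\Big(\frac{2^\gamma\lambda-1}{2^\gamma-1}\Big)^{\lfloor3\gamma/\eta\rfloor+1}.
\end{equation}
They depend only on $H$, $r$ and $a$.

\begin{corollary}\label{cor:extra}
Under the assumptions of Theorem \ref{thm:main},
\[
\sum_{j=0}^n\omega_j\,\bE G(Y^{h/2^j})=\bE G(Y(1))+o(h^a),\quad G\in\Cb^\infty(\R^m).
\]
For every $\tau>0$, the number $\bE G(Y(1))$ can be estimated with root mean square error $\eps$ using $O(\eps^{-2-\tau})$ arithmetic operations, standard normal variables, and evaluations of $\Psi$ and $G$.
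\end{corollary}

\begin{proof}
Let $Tf(h)=f(h/2)$. The operator $(2^\gamma T-1)^{l+1}$ annihilates $h^\gamma\log^lh$, and the polynomial \eqref{eq:weights} equals one at $\lambda=1$. This gives the first claim. For the second, take $N$ of order $\eps^{-1/a}$, and estimate each of the $n+1$ expectations from $O(\eps^{-2})$ independent samples. The variances are bounded, because $G$ is. Even with a Cholesky factorization of the covariance of the increments, one sample costs $O(N^3)$. It suffices to take $a\ge3/\tau$.
\end{proof}

\begin{remark}
The corollary is asymptotic. The number of levels and the constants grow with $a$, and we have made no attempt to minimize them.
\end{remark}

\section{Application to non-smooth test functions}\label{sec:tv}

For Brownian noise, Bally and Talay \cite{BT} showed that nondegeneracy of the equation can replace smoothness of $G$. We prove a version of this to all orders for the Wong--Zakai scheme with $H\in(\frac14,\frac12]$. We combine their localization with an interpolation argument, a method developed for probability laws in \cite{BaCa}.

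Let $\mathbb D^{l,q}$ be the Malliavin--Sobolev spaces associated with $B$, and let $\sigma$ and $\sigma_h$ be the determinants of the Malliavin matrices of $Y(1)$ and $Y^h$. We say that $Y(1)$ is nondegenerate if $\sigma^{-1}$ has moments of all orders. By \cite{CHLT} this holds under H\"ormander's condition, that is, if $V_1,\dots,V_d$ and their iterated brackets with $V_0,\dots,V_d$ span $\R^m$ at $y_0$. We use the following result of Inahama \cite[Section 7]{InaWZ}: for the Wong--Zakai scheme, $Y(1)$ and $Y^h$ belong to all $\mathbb D^{l,q}$, and there is $\gamma_0>0$ such that
\begin{equation}\label{eq:ina}
\|Y^h-Y(1)\|_{\mathbb D^{l,q}}\le C_{l,q}h^{\gamma_0}\quad\text{for all }l\text{ and }1<q<\infty.
\end{equation}

\begin{theorem}\label{thm:tv}
Let $H\in(\frac14,\frac12]$ and $\Psi=\Psi_\infty$, and let $Y(1)$ be nondegenerate. There are Schwartz functions $q_{\gamma,l}$ on $\R^m$ such that, for every $a>0$,
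\[
\sup_{|G|\le1}\Big|e(h)-\sum_{\gamma\in\Gamma,\ \gamma\le a}\ \sum_{0\le l\le3\gamma/\eta}h^\gamma\log^lh\int_{\R^m}Gq_{\gamma,l}\,\dd y\Big|=o(h^a),
\]
where the supremum is over Borel functions. In particular, the extrapolation \eqref{eq:weights} has order $a$ in total variation.
\end{theorem}

\begin{proof}
Take $\zeta\in C_c^\infty((\frac12,2))$ with $0\le\zeta\le1$ and $\zeta=1$ near $1$, and put $Z_h=\zeta(\sigma_h/\sigma)$. By \eqref{eq:ina} and Markov's inequality,
\begin{equation}\label{eq:loc}
\bP(Z_h\ne1)=O(h^A)\quad\text{for every }A.
\end{equation}
For each $n\ge0$, the variable $Z_h\sigma_h^{-n}$ is $\sigma^{-n}$ times a fixed $C_c^\infty$ function of $\sigma_h/\sigma$. It is therefore bounded in every $\mathbb D^{l,q}$, uniformly in $h$. Malliavin integration by parts \cite[Section 2.1]{Nualart} gives
\[
\big|\bE\big(Z_h(Y^h)^{\alpha'}\partial^\alpha f(Y^h)\big)\big|\le C_{\alpha,\alpha'}\sup|f|,\quad f\in\Cb^\infty.
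\]
Hence the functions $\phi_h(\xi)=\bE(Z_h\ee^{\ii\xi\cdot Y^h})$ form a bounded set in the Schwartz space $\cS$.

Write $\|\phi\|_{(R)}=\sup_\xi(1+|\xi|)^{-R}|\phi(\xi)|$. Let $\phi_{\gamma,l}(\xi)$ be the value of $c_{\gamma,l}$ at $y\mapsto\ee^{\ii\xi\cdot y}$, and let $\phi_{0,0}$ be the characteristic function of $Y(1)$. By \eqref{eq:main} and \eqref{eq:loc}, for every $a$ there are $R$ and $a'>a$ with
\begin{equation}\label{eq:four}
\Big\|\phi_h-\sum_{\gamma\le a}\sum_l\phi_{\gamma,l}\,h^\gamma\log^lh\Big\|_{(R)}\le Ch^{a'},
\end{equation}
where the sum includes $(\gamma,l)=(0,0)$.

For every continuous seminorm $\|\cdot\|'$ on $\cS$ and every $\tau\in(0,1)$ there is another one, $\|\cdot\|''$, such that
\begin{equation}\label{eq:interp}
\|\phi\|'\le\|\phi\|_{(R)}^{1-\tau}(\|\phi\|'')^\tau,\quad\phi\in\cS.
\end{equation}
For the $L_2$ norm this follows by writing $|\phi|=|\phi|^{1-\tau}|\phi|^\tau$. The general case follows because the norms $\|(|\xi|^2-\Delta)^n\phi\|_{L_2}$ generate the topology of $\cS$ and are log-convex in $n$.

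We claim that $\phi_{\gamma,l}\in\cS$. Use \eqref{eq:four} with $a=\gamma+2$, and let $\cP$ be the span of the functions of $h$ that occur in it. This space is invariant under dilations. If $n=\dim\cP$, then $p\in\cP$ is determined by $p(1),p(\frac12),\dots,p(2^{1-n})$, since $j\mapsto p(2^{-j})$ solves a linear recurrence of order $n$. We apply this to $x\mapsto p(hx)$. It follows that the coefficient of $p$ with index $(\gamma,l)$ equals $\sum_{j<n}b_j(h)p(h/2^j)$, with weights $b_j(h)=O(h^{-\gamma-1})$ that do not depend on $p$. Put $\tilde\phi_h=\sum_jb_j(h)\phi_{h/2^j}$. Then $\|\tilde\phi_h-\phi_{\gamma,l}\|_{(R)}\le Ch$, while $\tilde\phi_h=O(h^{-\gamma-1})$ in $\cS$. By \eqref{eq:interp} with small $\tau$, we have $\tilde\phi_{h/2}-\tilde\phi_h=O(h^{1/2})$ in $\cS$. Thus $\tilde\phi_{2^{-j}}$ converges in $\cS$, and the limit is $\phi_{\gamma,l}$.

Consequently the remainder in \eqref{eq:four} is bounded in $\cS$, and by \eqref{eq:interp} it is $o(h^a)$ in $\cS$. We take inverse Fourier transforms, which defines $q_{\gamma,l}$. This gives the expansion in $L_1(\R^m)$ of the density of the measure $\bE(Z_h;\,Y^h\in\cdot)$. By \eqref{eq:loc}, that measure differs from the law of $Y^h$ by $O(h^A)$ in total variation, for every $A$.
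\end{proof}

\end{document}
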